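\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amssymb,color,enumerate}
\definecolor{darkblue}{rgb}{0,0,0.7}
\newcommand{\Dfn}[1]{\emph{\color{darkblue}#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openproblem}[theorem]{Open Problem}

\newcommand{\wo}{w_\circ}
\newcommand{\cc}{\mathbf c}
\newcommand{\R}{\mathbb R}
\newcommand{\KK}{\mathbb K}
\newcommand{\OO}{\mathcal O}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\lc}{\mathsf c}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\sign}{sign}

\title[Multi-associahedra in bounded codimension]{Subword complexes and multi-associahedra do not embed linearly in bounded codimension}
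\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that spherical subword complexes can be arbitrarily far from having a realization with flat faces. For every $e$, the multi-cluster complexes of types $A$, $B$ and $D$ admit no linear embedding, and not even a linear immersion, in codimension $e$, once the rank and the parameter $k$ are large. Nor are they subcomplexes of any polytope or fan whose dimension exceeds the expected one by at most $e$. For large $k$, the necessary codimension is at least logarithmic in the rank. The proof combines a structure theorem for Ramsey-homogeneous vector configurations with a game on wiring diagrams.
\end{abstract}

\maketitle

\section{Introduction}

\emph{Subword complexes} were defined by A.~Knutson and E.~Miller, who proved that they are vertex-decomposable balls or spheres and asked whether the spheres are polytopal \cite[Question~6.4]{KM}. C.~Ceballos, J.-P.~Labb\'e and C.~Stump reduced this question, in finite type, to the family of \emph{multi-cluster complexes}, and conjectured that these are dual to polytopes called \emph{generalized multi-associahedra} \cite[Section~9]{CLS}. In type $A$ this is a conjecture of J.~Jonsson on $k$-triangulations of a polygon \cite{Jon}, and in type $B$ it goes back to D.~Soll and V.~Welker \cite{SW}.

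Polytopes are known for root-independent words \cite{PS} and, more generally, for double root free words \cite{BGS,Li}. For multi-associahedra with $k\ge2$ and rank at least $3$, only a few small polytopes have been published \cite{BP,CS}. This has led to a search for weaker realizations. N.~Bergeron, C.~Ceballos and J.-P.~Labb\'e used Gale duality to construct complete fans in type $A_3$ \cite{BCL}; see \cite{Lab} for the underlying theory and \cite{Man,CS} for further fans. L.~Crespo Ruiz and F.~Santos showed that a natural construction from rigidity theory fails when $k\ge3$ and the rank is at least $5$ \cite{CS}.

In this article, we show that a much weaker request cannot be met either. We give up convexity and completeness, we allow any fixed number of additional dimensions, and we only ask that the faces be flat simplices which intersect properly near each point. Large multi-cluster complexes still have no realization. Spheres that are not complete fans were constructed by G.~Ewald and C.~Schulz \cite{ES}, and the difference between linear and piecewise linear embeddability was studied by U.~Brehm and K.~Sarkaria \cite{BS}. Here the gap is unbounded, and it occurs in a natural family of vertex-decomposable spheres, all of which embed piecewise linearly in codimension one.

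\medskip

In Section~\ref{sec:main}, we recall the objects and state the results. In Section~\ref{sec:general}, we use the Gale dual point of view of \cite{BCL} and Ramsey's theorem to turn realizations into sign functions on words. In Section~\ref{sec:game}, we study a game in which small ambiguities of a word are assembled into two reduced expressions of one permutation (Proposition~\ref{prop:game}). In Section~\ref{sec:tokens}, we prove that the sign functions in question always have such ambiguities (Proposition~\ref{prop:token}). Section~\ref{sec:proof} contains the proof of the main result (Theorem~\ref{thm:main}), and Section~\ref{sec:open} lists open problems.

\section{Definitions and main results}\label{sec:main}

Throughout, $(W,S)$ is a finite Coxeter system, $\wo$ is its longest element, $N=\ell(\wo)$, and $\cc$ is a reduced word for a Coxeter element $c$.

\subsection{Subword complexes and multi-cluster complexes}

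For a word $Q$ in $S$, the faces of the \Dfn{subword complex} $\Delta(Q,\wo)$ are the sets of positions whose complement contains a reduced expression of $\wo$. If $Q$ contains such an expression, this is a sphere of dimension $|Q|-N-1$ \cite{KM}. The link of a face $F$ is $\Delta(Q\setminus F,\wo)$. The \Dfn{multi-cluster complex} is $\Delta^k_c(W)=\Delta(\cc^k\mathbf w_\circ(\cc),\wo)$, where $\mathbf w_\circ(\cc)$ is the leftmost reduced expression of $\wo$ in $\cc\cc\cc\cdots$. In type $A_n$ it is the complex of $k$-triangulations of a convex $(n+2k+1)$-gon, and in type $B_n$ it is the complex of centrally symmetric $k$-triangulations of a $(2n+2k)$-gon; see \cite[Section~2]{CLS}.

\subsection{Realizations with flat faces}

Let $\Delta$ be a pure simplicial complex of dimension $d-1$. A \Dfn{fan realization} of $\Delta$ in $\R^p$ assigns a vector $\rho_q\in\R^p$ to each vertex $q$, so that the faces span simplicial cones meeting in common faces. The fan need not be complete. Equivalently, there is no nonzero dependence $\sum\lambda_q\rho_q=0$ for which $\{q:\lambda_q>0\}$ and $\{q:\lambda_q<0\}$ are both faces.

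\begin{definition}
The \Dfn{excess} of $\Delta$ is the least $e$ such that $\Delta$ has a fan realization in $\R^{d+e}$.
\end{definition}

A sphere has excess $0$ exactly when it is realized by a complete simplicial fan. Passing to a link does not increase the excess, as one sees by dividing by the span of the face. A map $|\Delta|\to\R^{d-1+e}$ which is affine on each face is a \Dfn{linear embedding in codimension $e$} if it is injective, and a \Dfn{linear immersion} if it is locally injective.

\subsection{Main results}

\begin{theorem}\label{thm:main}
There is a constant $C$ with the following property. For every $e\ge0$ there is $k_e$ such that, if $W$ has a standard parabolic subgroup of type $A_n$ with $n\ge C^{e+1}$ and if $k\ge k_e$, then $\Delta^k_c(W)$ has excess greater than $e$. The same holds for the link of one of its vertices.
\end{theorem}

\begin{corollary}\label{cor:embedding}
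Let $e\ge 0$, let $W$ be of type $A_n$, $B_n$ or $D_n$ with $n\ge C^{e+1}+1$, and let $k\ge k_e$. The $(kn-1)$-sphere $\Delta^k_c(W)$
\begin{enumerate}[(i)]
\item has no linear embedding, and no linear immersion, in codimension $e$;
\item is not a subcomplex of the boundary complex of a polytope of dimension at most $kn+e$.
\end{enumerate}
\end{corollary}

\begin{proof}
In an immersion as in (i), the edge directions at a vertex give a fan realization of its link in $\R^{kn-1+e}$. In (ii), the cones from an interior point give a fan realization in $\R^{kn+e}$.
\end{proof}

Already the case $e=0$ answers the question of Knutson and Miller in the negative and disproves the conjectures of \cite{Jon,SW,CLS}.

\begin{remark}
The constant $C$ and the numbers $k_e$ produced by the proof are very large. We obtain no information on small rank or on small $k$.
\end{remark}

\section{General results on words and sign functions}\label{sec:general}

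Until the end of Section~\ref{sec:tokens}, we work in type $A$.

\subsection{Wiring diagrams}\label{sec:wiring}

A word in $s_1,\dots,s_n$ moves $n+1$ \Dfn{lines} on $n+1$ \Dfn{tracks}. Line $i$ starts on track $i$, and the letter $s_i$, often written $i$, exchanges the lines on tracks $i$ and $i+1$. We list lines from bottom to top. A word is reduced if and only if, at each letter, the line moving up is the smaller of the two.

A \Dfn{bundle} is a set of lines with consecutive labels lying on consecutive tracks. A \Dfn{pass} moves the bundle by one track: either the largest unused line among those smaller than the bundle moves up to just above the bundle, or the smallest unused line among those larger than the bundle moves down to just below it. The moving line is smaller, respectively larger, than every line it crosses. Hence a sequence of passes, interleaved with letters acting inside the bundle, is reduced whenever these letters induce a reduced word on the bundle.

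\subsection{Stationary sign functions}

\begin{definition}
A function $\chi$ from the words of length $D$ in a finite alphabet to $\{\pm1\}$ is \Dfn{stationary} if, for every $L$, there are vectors $v_z(t)\in\R^D$, for each symbol $z$ and each \Dfn{time} $t\in\{1,\dots,L\}$, such that
\[
\chi(z_1\cdots z_D)=\sign\det\big(v_{z_1}(t_1),\dots,v_{z_D}(t_D)\big)\qquad\text{for all } t_1<\dots<t_D .
\]
\end{definition}

Fixing a prefix and a suffix gives a stationary function of the remaining letters: place the fixed letters at the first and last times, and divide by the span of their vectors.

Let $P$ be a word in $S$, and let $K$ be a set of $D-1$ of its positions. Give the letters of $P$ increasing times, and put $\lambda_K(q)=\det(v_K,v_q)$ for each position $q$. The signs of these numbers depend only on $\chi$. We call $(P,K)$ an \Dfn{obstruction} for $\chi$ if each of the sets $\{\lambda_K\ge0\}$ and $\{\lambda_K\le0\}$ contains a reduced expression of $\wo$.

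\begin{proposition}\label{prop:gale}
Let $e<N$. If $\Delta(\cc^k,\wo)$ has excess at most $e$ for infinitely many $k$, then some stationary function on the words of length $D=N-e$ in $S$ has no obstruction.
\end{proposition}

\begin{proof}
Take such a $k>N$, so that every position is a vertex, and a fan realization in $\R^{kn-N+e}$. Its space of dependences contains a subspace $\Lambda$ of dimension $D$. The vectors whose positive and negative supports are both faces form a closed cone, which meets $\Lambda$ only in $0$. This remains true after a small perturbation of $\Lambda$. So we may assume that $\Lambda$ is the row space of a $D\times kn$ matrix with nonzero maximal minors. Let $v_s(t)$ be the column of the letter $s$ in the $t$-th copy of $\cc$.

Each $D$-set of times defines a sign function on words, and there are finitely many such functions. By Ramsey's theorem, one function $\chi$ is shared by all $D$-subsets of arbitrarily large sets of times, as $k$ grows. Thus $\chi$ is stationary. If $(P,K)$ were an obstruction, we could embed $P$ in $\cc^k$ using such times. Then $q\mapsto\det(v_K,v_q)$ would be a nonzero vector of $\Lambda$ whose positive and negative supports are faces.
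\end{proof}

\subsection{Dominant terms}

Long sequences of vectors contain subsequences whose coordinates, in a suitable basis, grow at very different rates; see B.~Bukh and J.~Matou\v sek \cite{BM} and A.~P\'or \cite{Por}. We use a limiting form of this idea.

A \Dfn{model} consists of real closed fields $\KK_0\subseteq\KK$, an open interval of rational times, and, for each symbol $z$, vectors $e_{z,1},\dots,e_{z,d_z}\in\KK_0^D$ and positive elements $\alpha_{z,j}(t)\in\KK$, subject to two conditions.
\begin{enumerate}[(M1)]
\item The sign of a polynomial over $\KK_0$ in the elements $\alpha_{z,j}(t_i)$, where $t_1<\dots<t_p$, does not depend on the choice of these times.
\item For $r_{z,j}=\alpha_{z,j+1}/\alpha_{z,j}$ and $t<t'$, the ratio $r_{z,j}(t')/r_{z,j}(t)$ exceeds every integer.
\end{enumerate}
The model \Dfn{represents} $\chi$ on a word if the vectors $v_z(t)=\sum_j\alpha_{z,j}(t)e_{z,j}$ give that word the sign prescribed by $\chi$.

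Expand the determinant of a word by multilinearity. Its terms correspond to \Dfn{transversals}, that is, to choices of one vector $e_{z,j}$ for each letter. The ratio of two different nonzero terms is infinite or infinitesimal. Indeed, otherwise it would be bounded above and below for all times by (M1), while moving a letter at which the terms differ changes it by an infinite factor. The sign is therefore that of a single \Dfn{dominant term}.

\begin{lemma}\label{lem:model}
Every stationary function is represented by a model on all words.
\end{lemma}

\begin{proof}
By Ramsey's theorem and compactness, $\chi$ is realized over a real closed field $\KK$ by an order-indiscernible sequence $(v_z(t))_z$, $t\in\mathbb Q$. Let $\KK_0$ be the real closure of the field generated by the coordinates at the times outside $(0,1)$. Fix $z$, write $v=v_z$, and choose times $p_1<\dots<p_{D-1}<0$ and $1<q_1<\dots<q_{D-1}$. Put
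\[
\varphi_j(x)=\chi(z\cdots z)\det\big(v(p_1),\dots,v(p_{j-1}),x,v(q_j),\dots,v(q_{D-1})\big),
\]
and $\alpha_{z,j}(t)=\varphi_j(v(t))>0$ for $t\in(0,1)$. Then (M1) holds.

Let $[t,t']$ be the same signed determinant with $v(t),v(t')$ in place of $x,v(q_j)$. For increasing times between $p_{j-1}$ and $q_{j+1}$, denoted by $1,2,\dots$, the Pl\"ucker relation gives
\[
X_{1234}:=\frac{[1,3][2,4]}{[1,2][3,4]}=1+\frac{[1,4][2,3]}{[1,2][3,4]},
\qquad (X_{1234}-1)(X_{2345}-1)=X_{1245}>1 .
\]
By indiscernibility, $X>2$ for all increasing quadruples. For $(p_j,t,t',q_j)$ this says that $r_{z,j}(t')/r_{z,j}(t)>2$, and subdividing $[t,t']$ gives (M2). By (M2), the matrix $(\varphi_j(v(t_i)))$ has a dominant diagonal term. So the $\varphi_j$ are independent, and we let $(e_{z,j})_j$ be the dual basis.
\end{proof}

\section{A game on wiring diagrams}\label{sec:game}

Two players write a word from left to right. \Dfn{Builder} may append letters, or open a \Dfn{site} at an index $i$. In the second case, the opponent appends one of the three \Dfn{tokens}
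\[
\text{(I)}\quad \ul{s_i}\,s_{i+1}\,\ul{s_i},\qquad
\text{(II)}\quad \ul{s_{i+1}}\,s_{i+2}\,\ul{s_{i+1}},\qquad
\text{(III)}\quad \ul{s_i}\ \ul{s_{i+2}},
\]
and gives it a sign $\eta\in\{\pm1\}$. The underlined letters are \Dfn{variable}. A \Dfn{branch} is obtained by keeping exactly one variable letter of each token. If the letters of a site are numbered $1,2,3$, a branch thus contains $12$ or $21$ for kind I, $23$ or $32$ for kind II, and $1$ or $3$ for kind III. We impose one rule: \emph{a site may be opened only if each of $12,21,23,32$ extends some branch to a reduced word.}

\begin{definition}
A \Dfn{conflict} consists of a set of \Dfn{active} tokens which includes the last token, a choice of one variable letter in every other token, and signs on the variable letters of the active tokens, such that
\begin{enumerate}[(i)]
\item the two signs in an active token multiply to its sign $\eta$;
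\item deleting the negative letters and deleting the positive letters give two reduced expressions of the same permutation.
\end{enumerate}
\end{definition}

Reversing the signs of all variable letters in a conflict gives a conflict.

\begin{proposition}\label{prop:game}
With enough lines, Builder can force a conflict in a bounded number of moves.
\end{proposition}

We prove this in three steps.

\subsection{Basic conflicts}

\begin{lemma}\label{lem:basic}
For each kind and each sign $\eta$, there is a conflict on at most $12$ lines with at most $12$ tokens, all of them active and of this kind and sign.
\end{lemma}

\begin{proof}
For kind III, take $\ul1\,\ul3\cdot\ul1\,\ul3$ with signs $++--$ or $+--+$. Kinds I and II differ only by a shift of the indices. For $\eta=-1$, use the reduced expressions $12\cdot32\cdot12$ and $21\cdot23\cdot21$ of the same permutation. For $\eta=1$, consider the word
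\[
\ul3\,4\,\ul3\cdot\ul1\,2\,\ul1\cdot3\cdot\ul1\,2\,\ul1\cdot43 .
\]
Keeping the variable letters of the first two tokens gives a reduced word which puts five lines in the order $(5,4,3,2,1)$. Keeping those of the third token gives a reduced word for $(5,3,4,1,2)$. In both cases the pairs $\{1,2\}$, $\{3,4\}$ and the line $5$ cross one another. In the first case, in addition, each pair crosses internally.

Now take four pairs $P<P'<Q<Q'$ and four larger lines. Use the word above four times, to cross $(P',Q)$, $(P,Q)$, $(P',Q')$ and $(P,Q')$ in this order. Each time, bring the next large line down to play the role of $5$, and then send it below all the pairs. Choose the signs so that the positive letters give internal crossings in the first and last copies, and the negative letters give them in the other two. In either word, each pair crosses internally exactly once.
\end{proof}

\subsection{The game with switches}

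In the \Dfn{virtual game}, Builder may also append a \Dfn{switch}. This is a letter which may be kept or omitted, the choice being the same in both words of a conflict.

Builder wins the virtual game on $M$ lines, for $M$ large, as follows. In each round, Builder appends the word $(s_1\cdots s_{M-1})^{\binom M2}$ as switches, and then opens a site. The sites lie on disjoint quadruples of tracks near the middle. Builder stops as soon as twelve tokens have the same kind and sign, which takes at most $67$ rounds. Match the tokens of the corresponding basic conflict with the most recent of these. Form a bundle from the lines of the basic conflict and four further lines for each other token. Between consecutive tokens, use passes to bring the right lines to the next site. Since the switches of a round contain every reduced word, this can be done by setting the switches, and the result is a conflict.

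A \Dfn{resting branch} is one in which all switches are omitted. Resting branches are reduced, and they show that the rule on sites is respected. The two contributions of a token leave their only descent in different places. Therefore, at any moment and for any two adjacent tracks, some resting branch has the lines on these tracks in increasing order.

\subsection{Simulating switches}

A real play \Dfn{simulates} a virtual play if the following data are given: $M$ \Dfn{special} lines with consecutive labels, an identification of the virtual tokens with a subsequence of the real ones, and, for every setting of the switches, a choice of one variable letter in each other real token. We require the following whenever a setting of the switches and an arbitrary set of variable letters of the virtual tokens give a reduced virtual word. The corresponding real word is reduced, its special lines cross as in the virtual word, and at each virtual token and at the end they occupy an interval of tracks that does not depend on these choices.

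For a fixed setting of the switches, the other lines follow fixed paths. So a virtual conflict gives a real conflict at the moment its last token is played. Proposition~\ref{prop:game} therefore follows from the next lemma.

\begin{lemma}
For each $j$, Builder can force, with boundedly many lines and moves, a conflict or a simulation of the first $j$ moves of the virtual strategy above.
\end{lemma}

\begin{proof}
We use induction on $j$. A virtual site is simulated by a real site. Suppose that the next move is a switch.

We make two remarks. First, Builder can run a strategy several times on disjoint blocks of consecutive lines. Afterwards, the tracks of different blocks can be interleaved in any way by letters that are reduced in all branches. In the same way, a new smallest or largest line can be inserted anywhere. When we \emph{keep} one copy, we fix a resting branch in the other. Second, call a line \emph{small} or \emph{large} if it is smaller or larger than the special lines of the kept copy. Suppose that the special lines occupy the same tracks in all relevant words, and that every other track between them is always small or always large. Then the special tracks can be made consecutive, by moving the small tracks up, topmost first, and then the large tracks down. So it suffices to reach such a position.

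\emph{Preparation.} Take two simulations, on a lower and an upper block. Let $u,v$ and $U,V$ denote the lines on the two tracks of the switch in these copies. With two new smallest lines $f<f'$, arrange six consecutive tracks as $(u,U,f,f',v,V)$, and open a site on the last four. These four lines are increasing. The possible results on the four tracks are
\[
\begin{array}{c|l|l|l}
\text{kind}&\text{main choice}&\text{delayed choice}&\text{we keep}\\\hline
\mathrm I&21:\ (v,f,f',V)&12:\ (f',v,f,V)&\text{the lower copy}\\
\mathrm{II}&32:\ (f,V,f',v)&23:\ (f,v,V,f')&\text{the upper copy}\\
\mathrm{III}&3:\ (f,f',V,v)&1:\ (f',f,v,V)&\text{the upper copy.}
\end{array}
\]
For kind I, move $U$ below $u$. For kind II, move the first of the four tracks up past the next two. For kind III, move the first two up past the last two. In every case, renaming the two lines of the kept copy $U,V$, three consecutive tracks read
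\[
(U,V,d)\ \text{ in the main choice},\qquad (U,d',V)\ \text{ in the delayed choice},
\]
with $d,d'$ small. We call this a copy \emph{prepared from above}. The game is symmetric under turning the diagram upside down, so Builder can also force a copy \emph{prepared from below}.

\emph{The switch.} Take a copy prepared from below, with lines $u,v$, on a lower block, and a copy prepared from above on an upper block. Interleave them so that the three distinguished tracks of the first lie directly below those of the second. In the main choices, four consecutive tracks now read $(u,v,U,V)$. Open a site there; suitable resting branches show that this is allowed.

For kind III, keep the upper copy in its main choice, and fix a branch of the lower copy with $u<v$. The choices $1$ and $3$ omit and perform the switch.

For kind II, keep the upper copy, and fix the lower copy in its main choice. Note that $v<d,d'$. On the four tracks starting with that of $v$, we have three possibilities:
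\[
\begin{array}{lll}
B:&\text{main and }23,&(U,V,v,d),\\
A:&\text{main and }32,&(V,v,U,d),\\
B':&\text{delayed and }23,&(U,d',v,V).
\end{array}
\]
Here $B$ and $B'$ omit the switch and are always reduced, while $A$ performs it and is reduced if $U<V$. Insert a new smallest line $f$ above the first of these tracks, and open a site on $f$ and the next three tracks. They read $(f,V,v,d)$, $(f,v,U,d)$ and $(f,d',v,V)$ in $B$, $A$ and $B'$. The words $12,21,23$ extend $A$, and $32$ extends $B'$, so the site is allowed. According to the kind of the new token, we use
\[
\begin{array}{c|l|l}
\text{kind}&\text{switch omitted}&\text{switch performed}\\\hline
\mathrm I&B,\ 12:\ (V,v,f,d)&A,\ 21:\ (U,f,v,d)\\
\mathrm{II}&B',\ 32:\ (f,V,d',v)&A,\ 23:\ (f,U,d,v)\\
\mathrm{III}&B',\ 3:\ (f,d',V,v)&A,\ 1:\ (v,f,U,d).
\end{array}
\]
All these crossings are reduced. In each row the special line lies on the same track, and the other three lines are small, as required.

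If the site on $(u,v,U,V)$ receives a token of kind I, we keep the lower copy and argue upside down.
\end{proof}

\section{Tokens of stationary sign functions}\label{sec:tokens}

In this section, we show that any stationary function can serve as the opponent in the game.

\subsection{Windows and fillings}\label{sec:windows}

Fix a bundle and a long sequence of passes. Their letters are called \Dfn{fixed}, and the gaps between passes are called \Dfn{stops}. Let $\la,\lb,\lc$ be three consecutive generators which act inside the bundle at every stop. The stops are grouped into \Dfn{periods}, in each of which the bundle takes every position with this property. Thus every crossing inside the bundle, away from the two outermost tracks on either side, can be performed in each period by each of $\la,\lb,\lc$.

A \Dfn{window} is a run of consecutive stops. A \Dfn{filling} inserts \Dfn{free} letters, of \Dfn{type} $\la$, $\lb$ or $\lc$, at its stops. The types $\la,\lb$ are \Dfn{adjacent}, and so are $\lb,\lc$. Fix integers $A\ge2$ and $h\ge3A+2$. A set of free letters is \Dfn{rich} if every type occurs at least $A$ times. We reserve at least $h$ disjoint \Dfn{spare pairs} of adjacent tracks of the bundle, away from its ends. A free letter is \Dfn{idle} if it crosses a spare pair.

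We divide a window into two halves,
\[
\text{first stop},\ Z_1,\ W_1,\ Z_2\quad\big|\quad Z_3,\ W_2,\ Z_4,\ \text{last stop},
\]
where each \Dfn{zone} $Z_i$ has $h$ periods and each $W_i$ has at least $h$ periods. A filling is \Dfn{admissible} if
\begin{itemize}
\item each half contains $h$ free letters and is rich;
\item the first and the last stop each hold at most one letter, or two letters of adjacent types;
\item each period of a zone holds at most one free letter, these letters are idle, and within a half they use distinct spare pairs.
\end{itemize}
An admissible half is \Dfn{tidy} if none of its free letters lies in $W_i$, and \Dfn{open} if all of them do.

\begin{proposition}\label{prop:token}
Let $\chi$ be a stationary function on words as long as the admissible fillings. One of the following statements holds, possibly with left and right exchanged.
\begin{enumerate}
\item[(T)] There are a sign $\varepsilon$ and two tidy first halves $H,H'$, which differ only in the first stop and read there $(\la\lb,\lb\la)$, $(\lb\lc,\lc\lb)$ or $(\la,\lc)$, such that $\chi(HG)=\varepsilon\chi(H'G)$ for every open second half $G$.
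\item[(S)] There are a tidy first half $H$, rich multiplicities of $\la,\lb,\lc$ with sum $h$, and two adjacent types, such that for every open second half $G$ with these multiplicities, interchanging consecutive free letters of these two types in $G$ changes the sign of $\chi(HG)$.
\end{enumerate}
\end{proposition}

The rest of the section contains the proof. We assume that (S) fails in both directions.

\subsection{The leading scale}

Regard every fixed letter as a symbol of its own. Give each fixed letter one \emph{position}, each end stop two positions, and each other stop $h$ positions. A single letter in an end stop occupies the outer position. By Lemma~\ref{lem:model}, we can choose a model representing $\chi$ on the admissible fillings with $\sum d_z$ minimal. Every vector $e_{z,j}$ then occurs in the dominant term of an admissible filling, since otherwise it could be deleted. A \emph{step} is a pair $\sigma=(z,j)$ with $j<d_z$. Steps exist, because $\la$ occurs more than once.

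Put $X(t,t')=r_\sigma(t')/r_\sigma(t)$. By (M1), either $X(t,t')>X(t',t'')$ for all $t<t'<t''$, or the opposite inequality always holds; equality is excluded because $X(t',t'')$ increases with $t''$. We call $\sigma$ a \emph{left} or a \emph{right} step accordingly. Choose two times $t_-<t_+$, add their data to $\KK_0$, and keep only the times between them. After positive rescalings, we may assume that $\alpha_{z,1}=1$, that $r_\sigma(t_+)=1$ for left steps, and that $r_\sigma(t_-)=1$ for right steps. Let $Y_\sigma$ be $1/r_\sigma$ for a left step and $r_\sigma$ for a right step. Its values are infinite. Write $x\gg y$ if $x$ exceeds all powers of $y$. For a left step and $t<t'$ we have $Y_\sigma(t)>Y_\sigma(t')^2$, and so $Y_\sigma(t)\gg Y_\sigma(t')$ by subdivision. For a right step the order is reversed.

Say that $\sigma'$ \emph{dominates} $\sigma$ if all values of $Y_{\sigma'}$ exceed all values of $Y_\sigma$, and call the undominated steps \emph{top} steps. Exchanging left and right if necessary, some top step $\sigma$ is a left step. Then $Y_\sigma(t)>Y_{\sigma'}(t')$ for all $\sigma'$ and $t<t'$, since otherwise (M1) would make $\sigma'$ dominate $\sigma$. In particular, $\sigma$ dominates all right steps. So all top steps are left steps, and
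\begin{equation}\label{eq:scale}
Y_\sigma(t)\gg Y_{\sigma'}(t')\qquad\text{if $\sigma$ is top, and either $t<t'$ or $\sigma'$ is not top.}
\end{equation}
The set $\OO=\{x\in\KK_0:|x|<Y_\sigma(t)\}$ does not depend on the top step $\sigma$ or on $t$. It is a convex valuation ring. Elements of $\KK_0\setminus\OO$ exceed every product of $Y$'s in absolute value.

\begin{lemma}\label{lem:normal}
After changing the basis and rescaling the vectors of each symbol by a positive constant, all $e_{z,j}$ have coordinates in $\OO$, and some transversal of some admissible filling has unit determinant.
\end{lemma}

\begin{proof}
This is a form of weight splitting for valuated matroids \cite{Mur}; we include the argument. Fix an admissible filling. Use a transversal of maximal absolute determinant as a basis, indexed by the letters. Let $\mu_{xy}$ be the largest absolute $y$-coordinate of a vector of the letter $x$. Let $\mu\ge1$ be the largest geometric mean of these numbers along a directed cycle, loops included. Let $p_x\ge1$ be the largest product of numbers $\mu_{yz}/\mu$ along a path starting at $x$. Then $\mu_{xy}p_y/(\mu p_x)\le1$, with equality along an optimal cycle.

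Among the arcs for which this quotient is a unit, take a shortest cycle, of length $l$. It has no chords. So replacing the basis vectors on the cycle by vectors attaining the $\mu_{xy}$ multiplies the determinant by $\mu^l$ times a unit. By maximality, $\mu\in\OO$. Now multiply the $y$-coordinates by $p_y$ and the vectors of $x$ by $1/p_x$. If $x$ and $y$ carry the same symbol, then $\mu_{xy},\mu_{yx}\ge1$. Hence $p_x/p_y$ is a unit, and one factor can be used for both.
\end{proof}

\subsection{Tight sets}

We reduce all vectors modulo the maximal ideal of $\OO$. The \emph{level} of $e_{z,j}$ is the number of top steps $(z,i)$ with $i<j$. Let $V_z^l$ be the span of the reduced vectors of level at most $l$, and let $V_z$ be the span of all of them. By \eqref{eq:scale}, if a filling has an independent transversal, then its dominant term is an independent transversal with lexicographically smallest sequence of levels.

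A \emph{system} bounds the level of each letter $x$ of a filling, and so assigns to it a space $U_x=V_x^l$. For a set $T$ of letters, put $U_T=\sum_{x\in T}U_x$. By Rado's theorem \cite{Rado}, an independent transversal within these bounds exists if and only if $\dim U_T\ge|T|$ for all $T$. We then call the system \emph{feasible}, and we call $T$ \Dfn{tight} if $\dim U_T=|T|$. In a feasible system, the following facts follow from Rado's condition and submodularity.
\begin{itemize}
\item Unions and intersections of tight sets are tight.
\item A tight set $T$ contains every letter $x$ with $U_x\subseteq U_T$.
\item Replacing $U_x$ by a space $U'$ preserves feasibility, unless some tight set $T\not\ni x$ has $U'\subseteq U_T$. We then say that $T$ \emph{blocks} $U'$.
\end{itemize}

Suppose that a system for $w$ allows the dominant term, and that $T$ is tight. Then
\begin{equation}\label{eq:factor}
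\chi(w)=\sign(T)\,\chi'\,\chi'' ,
\end{equation}
where $\sign(T)$ is the sign of the shuffle moving $T$ to the front, $\chi'$ depends only on the sequence of letters in $T$ with their bounds, and $\chi''$ depends only on $U_T$ and the sequence of the other letters with their bounds. Indeed, in a basis adapted to $U_T$, each reduced determinant is a product of two minors. Lift these minors to units or to zero, multiply by the $\alpha$'s, and sum over $T$ and over its complement separately. The product of the two sums has the same dominant term as the determinant, up to $\sign(T)$ and a factor infinitely close to $1$. By (M1), the signs of the two sums do not depend on the times.

For a position $\tau\ge0$, let $w[\tau]$ be the system in which the letters at positions at most $\tau$ are bounded by their levels in the dominant term, and the others are unbounded. The letter at position $\tau$ has the least level whose space is not blocked in $w[\tau-1]$. A free letter is \emph{early} if its position is at most $\tau$, and \emph{late} otherwise. A tight set is \Dfn{splitting} if it contains some but not all free letters.

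The half containing $\tau$ can always be made tidy without moving a letter across $\tau$, by sending the letters of $W_i$ to vacant periods of the two neighboring zones. Similarly, the other half can be made open. Here position $0$ counts as part of the first half. Suppose that the bounds in $w[\tau]$ depend only on the numbers of early and late letters of each type. Then
\begin{equation}\label{eq:half}
\text{a tight set of $w[\tau]$ contains all or none of the free letters of the half not containing $\tau$.}
\end{equation}
Otherwise it separates two adjacent types in that half. Interchanging consecutive letters of these types changes only $\sign(T)$ in \eqref{eq:factor}, which gives (S).

In particular, if $w[0]$ is feasible, then it has no splitting set, and it stays feasible when a free letter changes its type. Any two admissible fillings are connected by moving or retyping one free letter at a time, passing through fillings with open halves. By Lemma~\ref{lem:normal}, $w[0]$ is therefore feasible for every admissible $w$. Call $\tau$ \emph{calm} if no admissible $w$ has a splitting set in $w[\tau]$. Thus $0$ is calm.

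\begin{lemma}\label{lem:calm}
Let $P_x$ be the space received by a free letter of type $x$ at position $1$. If all positions before $\tau$ are calm, then in the systems $w[\tau]$:
\begin{enumerate}[(i)]
\item every early letter of type $x$ has the space $P_x$;
\item the level of a fixed letter before $\tau$ does not depend on $w$;
\item the level of a fixed letter at $\tau$ depends only on the set of types of the late letters, and it does not depend on $w$ if $\tau$ is calm.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $\tau$; part (ii) follows from (iii) at earlier positions. A tight set of $w[\tau-1]$ either consists of fixed letters, and is then tight for all $w$, or contains all free letters, and then its span depends only on its fixed letters and on the late types. This gives the first claim in (iii).

Only sets of the first sort can block a free letter. So $P_x$ is well defined, and lower levels remain blocked. The space $P_x$ itself is never blocked, because a filling starting with $x$ is feasible. This gives (i).

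Finally, let $o$ be a fixed letter at $\tau$ whose level depends on $w$. There are $w$ and $\tilde w$, differing in one free letter $y$, such that $o$ has a lower level in $w$. Some tight set $T$ of $\tilde w[\tau-1]$ blocks this level, and it must contain all free letters. Then $(T\setminus\{y\})\cup\{o\}$ is a splitting set of $w[\tau]$.
\end{proof}

If all positions were calm, each symbol would use a single level in all dominant terms. For a symbol with a top step, this contradicts the minimality of the model. From now on, $\tau$ is the first position that is not calm, and $w$ is a filling with a splitting set $T$ in $w[\tau]$. By Lemma~\ref{lem:calm}, statement \eqref{eq:half} applies at $\tau$.

\subsection{Proof of Proposition~\ref{prop:token} when $\tau$ lies in the first half}

All types occur among the late letters, so the bounds at $\tau$ are the same for all admissible fillings. A tight set containing a late letter contains the letters of that type in the second half. By \eqref{eq:half} its span contains $V_\la+V_\lb+V_\lc$, so it contains all free letters. Hence $T$ contains an early letter and no late letter.

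Suppose that $\tau\ge2$, and make the first half tidy. If the first stop holds no letter of $T$, move its letters into the zones, and move a free letter of $T$ there. If it now holds a single letter, complete it with a letter of adjacent type from the first half. The set $T$ remains tight, for both orders of the first two letters and for every open second half. The factor $\chi''$ in \eqref{eq:factor} is the same for both orders, and $\chi'$ does not depend on the second half. This gives (T).

Suppose that $\tau=1$. Let $x$ be the first letter of $w$, and take $T=F\cup\{x\}$ to be the largest tight set without late letters. If $P_y\subseteq U_T$, then $F\cup\{y\}$ is tight with span $U_T$ in every filling starting with $y$. If this holds for all three types, then \eqref{eq:factor} gives (T) for the pair $(\la,\lc)$.

Otherwise, there are adjacent types $y,y'$ with $P_y\subseteq U_T$ and $P_{y'}\not\subseteq U_T$. We claim that in a filling starting with $y'y$, the space $P_y$ is not blocked for the second letter. A blocking set would contain no late letter, and it cannot consist of fixed letters only. So it would be of the form $F'\cup\{y'\}$. In a filling starting with $y$, the set $F'\cup\{y\}$ would then be tight with the same span. So $F\cup F'\cup\{y\}$ would be tight, with span containing $P_x$ and $P_{y'}$. Then $F\cup F'\cup\{x\}$ would be tight in $w[1]$ with that span, contradicting the maximality of $T$.

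Thus the system which gives $P_y$ to $y$ and leaves all other letters unbounded allows the dominant term for both beginnings $yy'$ and $y'y$. Applying \eqref{eq:factor} to $F\cup\{y\}$ gives (T). \qed

\subsection{Proof of Proposition~\ref{prop:token} when $\tau$ lies in the second half}

The first half is now early and rich. By \eqref{eq:half}, a tight set whose span contains some $P_x$ contains all early letters. In particular, $T$ contains all early letters and misses a late one. The position $\tau$ is not in the last stop, because moving the letters of that stop into $W_2$ would then give an infeasible system.

Let $\Sigma$ be the rule which gives the fixed letters their spaces in $w[\tau]$, the early letters the spaces $P_x$, and the late letters the spaces $V_x$. By Lemma~\ref{lem:calm}, if $\Sigma$ is feasible for an admissible filling, then it allows its dominant term, and its tight sets again satisfy \eqref{eq:half}. Retyping an early letter is then never blocked, and it does not affect the tight sets containing all early letters.

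It suffices to find two admissible fillings with tidy second halves which differ in the last stop as in (T), are feasible for $\Sigma$, and have a common tight set containing all early letters but not all letters of the last stop. Indeed, by Lemma~\ref{lem:calm}(iii) this persists for every open first half. In \eqref{eq:factor}, the factor $\chi'$ is then the same for the two fillings, and $\chi''$ does not depend on the first half. This is (T) with left and right exchanged.

Make the second half of $w$ tidy, and let $T_0$ denote the smallest tight set containing the early letters. If the last stop holds two letters, not both in $T_0$, we are done. Otherwise, as long as it holds a letter $z\in T_0$, move $z$ to a vacant period of $Z_4$ if $\tau$ lies before $Z_4$, and of $Z_3$ if not. In the second case $z$ becomes early. This preserves feasibility, since a set blocking $P_z$ would contain $T_0$. Some late letter remains outside $T_0$. So we may assume that the last stop holds a single letter $y\notin T_0$.

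Let $T$ now be the largest tight set avoiding $y$, and call a type $x$ \emph{inner} if $V_x\subseteq U_T$. Suppose first that
\begin{equation}\label{eq:case}
\text{some type $x$ adjacent to that of $y$ is inner, or occurs among the late letters.}
\end{equation}
Move a letter of type $x$ from the second half into the last stop, choosing a late one if possible. The system stays feasible and $T$ stays tight, so we are done.

If \eqref{eq:case} fails, let $x$ be a type adjacent to that of $y$. All letters of type $x$ in the second half are early, and there are at least two of them. So the first one lies in a period wholly before $\tau$, where it can be replaced by an idle letter of any type. We may therefore \emph{exchange} its type with that of $y$. The filling stays admissible. It stays feasible because $x$ is not inner, and $T$ is still the largest tight set avoiding $y$.

By such an exchange we may assume that $y$ has type $\lb$, and we may assume that \eqref{eq:case} still fails. If there is another late letter, it has type $\lb$, and exchanging $y$ to type $\la$ gives \eqref{eq:case}. Otherwise $y$ is the only late letter, and neither $\la$ nor $\lc$ is inner. Since $h\ge3A+2$, we can retype the first $h-2$ letters of the second half so that they are rich. The two fillings with $y=\la$ and $y=\lc$ are then as required. \qed

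\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proposition}\label{prop:obstruction}
There is a constant $C$ such that, for every $e\ge0$ and a suitable $n\le C^{e+1}$, every stationary function on the words of length $N-e$ in type $A_n$ has an obstruction.
\end{proposition}

The idea is to play the game $e+1$ times. Each conflict will save one letter of the set $K$.

\begin{proof}
Put $g=e+1$ and $A=12g$. Suppose that the strategy of Proposition~\ref{prop:game} uses $m_0$ lines and at most $B$ sites. Form a bundle from $g$ \emph{left} blocks and $g$ \emph{right} blocks of $m_0$ lines, $g$ \emph{reserve} blocks of $12$ lines, $r$ spare pairs, and two unused lines at each end. Let $u$ be the permutation reversing every block and every spare pair. Then $\ell(u)=r+O(g)$.

Choose passes as in Section~\ref{sec:windows}. By Section~\ref{sec:wiring}, there is a fixed suffix which turns every filling inducing a reduced word for $u$ into a reduced expression of $\wo$. So a stationary function $\chi$ on words of length $N-e$ can be evaluated on fillings with $\ell(u)-e$ free letters.

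\medskip\emph{The stages.} We play the game from left to right in a left block and, independently, from right to left in a right block. A stage starts with a window outside which all free letters have been chosen.

At the two ends of the window, insert the letters that Builder appends before the next site of each game, one per period, unless they have been inserted already. If necessary, add one idle letter, so that the number of free letters still to be placed is an even number $2h$. Shorten the window so that it contains none of these letters, and so that $\la,\lb,\lc$ act at its first and last stops as the letters of the two sites. Fix everything outside the window, and apply Proposition~\ref{prop:token} with the spare pairs not used so far.

In case (S), we stop. In case (T), say at the left end, the two contents of the first stop are the two contributions of a token. We give it the sign $\eta=-\varepsilon$ for kinds I and II and $\eta=\varepsilon$ for kind III, and we play it as the opponent's answer in the left game. We fix the idle letters of the tidy half, and $W_2$ becomes the new window. If the left game has no conflict yet, we keep one variable letter of the token. If it now has a conflict, we call the token a \Dfn{hole}. We then keep \emph{neither} variable letter, so that the new window receives $h+1$ free letters, and the next left game takes place in a fresh block. The right end is treated in the same way. We stop when there are $g$ holes.

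There are at most $2gB$ stages. Each stage essentially halves the number of free letters, losing $O(g)$ more, and halves the number of periods, losing $O(\ell(u))$ more. At least $2h-O(g)$ spare pairs are still unused. Therefore $r=2^{O(g)}$ spare pairs and $2^{O(g)}$ passes leave enough room for all stages and for the construction below. This gives $n\le C^g$.

\medskip\emph{The word $P$.} In each finished game, write both variable letters of the active tokens, and the prescribed variable letter of every other token. In an unfinished game, choose a reduced branch. In case (S), fix the tidy half $H$, and choose the branch on that side so that the letters in the end stop of $H$ extend it to a reduced word; the rule on sites makes this possible. The last window is then the window $W_i$ of the open half.

If there are $g$ holes, fill the last window with the crossings still missing from $u$, one per period, choosing their types so that the filling is rich. The missing crossings are the same for the two words of a conflict.

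If we stopped in case (S) with $g'<g$ holes, we do the same, except that we begin $g-g'$ reserve blocks with the basic conflict of kind I and sign $1$ from Lemma~\ref{lem:basic}. Each of its tokens is written in one stop, using the two adjacent types given by (S). We count these tokens as further stages, from left to right, and declare the last token of each copy a hole. All their variable letters have the same type. We choose the types of the other letters so that the last window has the multiplicities required by (S) when we keep one variable letter in each token that is not a hole, together with one further variable letter. This is possible because $A=12g$.

In both cases we obtain a word $P$ containing $g$ conflicts in different blocks. Deleting all negative letters, or all positive letters, gives a reduced expression of $\wo$. This remains true if the signs of some of the conflicts are reversed.

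\medskip\emph{The set $K$.} Let $x_i,x_i'$ be the variable letters of the active token of stage $i$. We consider sets $K$ consisting of one of $x_i,x_i'$ for each active token that is not a hole, together with all letters of $P$ other than the $x_i$ and $x_i'$. The two words of a conflict have the same length, so each uses half of its signed letters. Hence $|K|=N-g=(N-e)-1$, as required.

Order the columns of $v_K$ so that the letter chosen from $\{x_i,x'_i\}$ always occupies the same place. We claim that:
\begin{enumerate}[(a)]
\item if $q$ is a variable letter of an active token of a stage after $i$, then exchanging $x_i$ and $x_i'$ in $K$ multiplies the sign of $\lambda_K(q)$ by $\eta_i$;
\item if the token of stage $i$ is a hole, then $\sign\lambda_K(x_i')=\eta_i\sign\lambda_K(x_i)$.
\end{enumerate}
For a stage of type (T), the two words being compared differ only in that token, and they have the same rich filling of the window created at that stage. If all earlier tokens that are not holes, active or not, carry the variable letter kept during the construction, then the claims are exactly (T). The minus sign in $\eta=-\varepsilon$ accounts for moving the variable letter past the middle letter. Other choices in earlier tokens multiply the signs of both words by the same factor, by induction on the stage. For the further stages the same argument applies with (S), because the words compared have the required multiplicities.

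Multiply $\lambda_K$ by $\eta_i$ for each $i$ with $x_i'\in K$, and call the result $\lambda$. By (a), the signs of $\lambda$ at $x_i$ and $x_i'$ do not depend on the choices made at earlier stages. We choose $K$ by going through the active tokens from the last stage to the first.

In each conflict we meet the hole first. By (b), after reversing the signs of this conflict if necessary, $\lambda$ has the prescribed signs on both letters of the hole. Now consider another active token, with prescribed signs $\theta$ on $x_i$ and $\eta_i\theta$ on $x_i'$. If we put $x_i$ in $K$, then $\lambda(x_i)=0$, and $\lambda(x_i')$ has some sign $\zeta$. If we put $x_i'$ in $K$, then $\lambda(x'_i)=0$, and $\lambda(x_i)$ has the sign $-\eta_i\zeta$, since two columns have been exchanged. We make the first choice if $\zeta=\eta_i\theta$, and the second if $\zeta=-\eta_i\theta$. In either case the nonzero value has the prescribed sign.

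At the end, $\lambda$ is nonnegative on the positive letters, nonpositive on the negative letters, and zero on all other letters of $P$. Thus $(P,K)$ is an obstruction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $W'$ be of type $A_n$, with $n$ as in Proposition~\ref{prop:obstruction} and longest element $\wo'$. By Proposition~\ref{prop:gale}, there is $k'>\ell(\wo')$ such that $\Delta((\cc')^{k'},\wo')$ has excess greater than $e$ for each of the finitely many Coxeter words $\cc'$ of $W'$. Put $k_e=k'+1$.

Let $W$ contain $W'$ as a standard parabolic subgroup, let $k\ge k_e$, and let $\cc'$ be the restriction of $\cc$ to $W'$. The word $\mathbf w_\circ(\cc)$ contains a reduced expression $\mathbf r$ of $\wo'\wo$. So $(\cc')^{k'}\mathbf r$ is a proper subword of $\cc^k\mathbf w_\circ(\cc)$. For reasons of length, every reduced expression of $\wo$ in this subword uses all of $\mathbf r$. As in \cite[Theorem~3.7]{CLS}, it follows that $\Delta((\cc')^{k'},\wo')$ is the link of a nonempty face of $\Delta^k_c(W)$. Since passing to links does not increase the excess, both $\Delta_c^k(W)$ and the link of any vertex of this face have excess greater than $e$.
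\end{proof}

\section{Open problems}\label{sec:open}

A multi-cluster complex lies in the boundary of the simplex on its vertices, so its excess is less than $N$. For large $k$, the excess in type $A_n$ therefore lies between a constant multiple of $\log n$ and $\binom{n+1}2$.

\begin{openproblem}
Determine the order of growth of the excess of $\Delta^k_c(A_n)$ for large $k$.
\end{openproblem}

Our bound on $k$ depends on the codimension.

\begin{openproblem}
Is there a fixed $k$ for which the excess of $\Delta^k_c(A_n)$ tends to infinity with $n$?
\end{openproblem}

Finally, Section~\ref{sec:tokens} compares the magnitudes of determinants, and not only their signs.

\begin{openproblem}
Does Theorem~\ref{thm:main} remain true if vector configurations are replaced by oriented matroids?
\end{openproblem}

\end{document}
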